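\documentclass[11pt]{article}
\usepackage{fullpage,microtype,amsmath,amssymb,amsthm,algorithm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}

\title{Descending Random Walks for the Local Sparse Spanning Graph Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local algorithm for the sparse spanning graph problem is asked about one edge of a
connected $n$-vertex graph at a time. Its answers must describe a single connected spanning
subgraph with at most $(1+\eps)n$ edges. Lenzen and Levi proved that
$\tO(n^{2/3})\cdot\poly(\Delta/\eps)$ queries, time and random bits suffice on graphs of
maximum degree $\Delta$.

We give a short proof of their theorem, which also lowers $n^{2/3}$ to $\sqrt n$. This
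dependence on $n$ is optimal up to logarithmic factors. The algorithm keeps a fixed forest
and deletes any other edge when certain random walks from its two ends meet. One entropy
inequality shows that almost all of these edges are deleted. In a separate section we give a
variant of complexity $\tO(n^{1/2+\delta})\cdot\poly(\Delta/\eps)$, for any constant
$\delta>0$, whose output has stretch $O(\Delta\log n/\eps)$.
\end{abstract}

\section{Introduction}

In the Centralized Local model~\cite{RTVX11}, an algorithm reports one piece of a large
solution after reading a small portion of the input. Different calls share a random seed and
nothing else, and still their answers have to fit together.

We study the task of thinning out a graph without disconnecting it. A spanning tree is out of
reach, because a long path and a long cycle cannot be told apart with few queries. Levi, Ron
and Rubinfeld therefore allowed $\eps n$ surplus edges.

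\begin{defn}[\cite{LRR14}]
A \emph{Local Sparse Spanning Graph (LSSG) algorithm} receives $n$, $\Delta$, $\eps$, a random
seed, and query access to the incidence lists of a connected $n$-vertex graph $G=(V,E)$ of
maximum degree at most $\Delta$. Given $e\in E$, it reports whether $e\in E'$, for a set
$E'\subseteq E$ that depends only on $G$, the parameters and the seed, and satisfies:
\begin{enumerate}
\item $(V,E')$ is connected;
\item $|E'|\le(1+\eps)n$ with high probability (w.h.p.), meaning with probability at least
$1-n^{-c}$ for any prescribed constant $c>0$.
\end{enumerate}
\end{defn}

The main theorem of Lenzen and Levi~\cite{LL18} provides an LSSG algorithm whose query
complexity, seed length and running time are $\tO(n^{2/3})\cdot\poly(\Delta/\eps)$. Here and
below, $\tO$ suppresses powers of $\log n$.

\subsection{Our Contribution}

We prove this theorem with $\sqrt n$ in place of $n^{2/3}$ (Theorem~\ref{thm:main}). The proof
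has four steps.
\begin{itemize}
\item A truncated version of Kruskal's rule selects a forest whose trees have at least
$k=\Theta(\Delta\log n/\eps)$ vertices each. We keep this forest.
\item We define a random walk that moves along the trees and crosses lighter and lighter
edges. If walks from the two ends of an edge meet, the edge can safely be deleted.
\item Each step of the walk averages the distributions at the two ends of every edge.
Averaging very different distributions creates entropy, and entropy is at most $\ln n$. So for
all but $\eps n$ edges, the two distributions overlap substantially at some time.
\item By the birthday paradox, $\tO(\sqrt n)$ walks from each end of such an edge meet.
\end{itemize}

The proof in~\cite{LL18} builds Voronoi cells around random centers, splits them into
clusters, marks and ranks the cells, and joins clusters by three selection rules. It also needs
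the spanner algorithm of Elkin and Neiman~\cite{EN17} for vertices far from all centers, and a
restarting procedure to pass from expectation to high probability. The proof of
Theorem~\ref{thm:main} uses none of these. It treats expanding and non-expanding parts of the
graph alike, and its only randomness is in the steps of the walks. It is complete at the end
of Section~\ref{sec:local}.

\subparagraph*{Stretch.}
Besides their main theorem, Lenzen and Levi show that w.h.p.\ their subgraph has \emph{stretch}
$O(\log n\cdot(\Delta+\log n)/\eps)$: the ends of every deleted edge remain within this
distance. We claim no such bound for the algorithm of Theorem~\ref{thm:main}. To recover this
guarantee too, Section~\ref{sec:stretch} gives a variant with the smaller stretch
$O(\Delta\log n/\eps)$ and complexity $\tO(n^{1/2+\delta})\cdot\poly(\Delta/\eps)$.

\subsection{Related work}

Levi, Ron and Rubinfeld~\cite{LRR14} proved that $\Omega(\sqrt n)$ queries are necessary
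already for constant $\Delta$ and $\eps$. For general graphs, the construction of~\cite{LL18}
was developed further by Parter et al.~\cite{PRVY19} and Arviv et al.~\cite{ACLP23}. They
obtain trade-offs between size and stretch, shorter seeds and a better dependence on $\Delta$,
while retaining cells, clusters and marks. To our knowledge, $\tO(n^{2/3})$ has remained the
best bound for the LSSG problem on general bounded-degree graphs; see the account
in~\cite{PW26}. Under expansion assumptions, random walks achieve $\tO(\sqrt n)$ queries, as
shown by Levi, Medina and Tubul~\cite{LMT24} and by Peng and Wang~\cite{PW26}. Without a degree
bound, Bodwin and Fleischmann~\cite{BF23} achieve time $\tO(n/\eps)$.

Several of our tools are borrowed. Localized forms of Kruskal's algorithm appear
in~\cite{LRR14,LMRRS17}. Threading a tree on a cycle is the Euler tour technique~\cite{TV85}.
Finding cycles through collisions of $\tO(\sqrt n)$ walks comes from property
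testing~\cite{GR99,CGRSSS14}. Entropy serves as a potential for pairwise averaging in the
cut-matching game~\cite{KKOV07}, and its increments control the distance between walks from
adjacent vertices in~\cite{BDKY15}. What we add is the descending walk, which lets these tools
work together on an arbitrary graph. The sources for Section~\ref{sec:stretch} are given there.

\section{Preliminaries}

The graph $G$ is simple, $V=[n]$ with $n\ge2$, and a query returns the $i$th neighbor of a
vertex or reports that there is none. We may assume $0<\eps\le1$. We order the edges
lexicographically, call earlier edges \emph{lighter}, and write $E_{<e}$ for the set of edges
lighter than $e$.

An edge $\{u,v\}$ has two \emph{darts}: $a=(u,v)$, whose \emph{tail} is $u$, and its
\emph{reverse} $\bar a=(v,u)$. The set $X$ of all darts has size at most $\Delta n$. Darts are
ordered according to their edges, with ties broken by tails.

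The \emph{overlap} of two distributions on $V$ is $\ov(p,q)=\sum_v\min\{p(v),q(v)\}$, which is
one minus their total variation distance. The entropy $H(p)=-\sum_v p(v)\ln p(v)$ is concave
and lies in $[0,\ln n]$. Pinsker's inequality (see~\cite{CT06}) states that
$D(p\|q)=\sum_v p(v)\ln\frac{p(v)}{q(v)}$ is at least $2(1-\ov(p,q))^2$. The distance from
$m=(p+q)/2$ to either of $p$ and $q$ is half the distance between them, so
\begin{equation}\label{eq:gain}
2H(m)-H(p)-H(q)=D(p\|m)+D(q\|m)\ge(1-\ov(p,q))^2 .
\end{equation}
We use the following form of the birthday paradox. Put
$r(\gamma)=\lceil\sqrt n\,\rceil\cdot\lceil 3(c+5)\gamma^{-1}\ln n\rceil$.

\begin{lem}\label{lem:birthday}
Suppose $\ov(p,q)\ge\gamma>0$, and draw $r(\gamma)$ samples from each of $p$ and $q$, all
independently. Except with probability at most $n^{-c-2}$, some vertex is drawn from both.
\end{lem}
\begin{proof}
Let $w=\min\{p,q\}$, $z=\lceil\sqrt n\,\rceil$ and $L=r(\gamma)/z$. Call $v$ \emph{likely} if
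$w(v)\ge\gamma/(3n)$. Reveal the samples of $p$ in $z$ blocks of size $L$, and let $A$ be the
set of vertices seen so far. While $w(A)<\gamma/3$, the likely vertices outside $A$ have
$w$-mass at least $\gamma/3$, so the next block misses all of them with probability at most
$e^{-\gamma L/3}$. If no block fails in this way, then at the end
\[
q(A)\ge w(A)\ge\min\{\gamma/3,\;z\gamma/(3n)\}\ge\gamma/(3z).
\]
The $zL$ samples of $q$ then miss $A$ with probability at most $e^{-\gamma L/3}$. The total
failure probability is at most $(z+1)n^{-c-5}\le n^{-c-2}$.
\end{proof}

\section{An Algorithm Based on Descending Walks}\label{sec:walks}

Let $k$ be the smallest power of two with $k\ge 8\Delta\ln n/\eps$. If $n<k$, we read all of
$G$ with $O(k\Delta)$ queries and answer according to a fixed spanning tree. From now on
$n\ge k$.

\subsection{The Underlying Forest}

\subparagraph*{Trees.}
Let $F$ consist of every edge that is the lightest edge leaving some set of fewer than $k$
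vertices.

\begin{lem}\label{lem:forest}
$(V,F)$ is a forest in which every tree has at least $k$ vertices. Membership in $F$ can be
decided with $O(k\Delta)$ queries.
\end{lem}
\begin{proof}
A cycle that crosses a cut does so at least twice, so its heaviest edge is not in $F$. Hence
$F$ is acyclic. If a tree had fewer than $k\le n$ vertices, some edge of $G$ would leave it,
and the lightest such edge would be in $F$, which is absurd.

An edge $e=\{u,v\}$ is the lightest edge leaving some $U\ni u$ with $|U|<k$ if and only if the
component of $u$ in $(V,E_{<e})$ has fewer than $k$ vertices and avoids $v$. Indeed, any such
$U$ contains the component, and conversely the component can serve as $U$. So it suffices to
search $(V,E_{<e})$ from $u$ and from $v$, stopping each search at $k$ vertices.
\end{proof}

\subparagraph*{Tours.}
Let $\rho(a)$ be the dart that cyclically follows $a$ in the incidence list of its tail. Put
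$\pi(a)=\rho(\bar a)$ if the edge of $a$ is in $F$, and $\pi(a)=\rho(a)$ otherwise.

\begin{lem}\label{lem:tour}
For any forest $F\subseteq E$, the map $\pi$ is a permutation of $X$. Two darts lie on the same
cycle of $\pi$ if and only if their tails lie in the same tree of $(V,F)$.
\end{lem}
\begin{proof}
This is clear for $F=\emptyset$. Adding an edge between two trees swaps the images of its two
darts. These darts lie on different cycles, so the swap merges the two cycles.
\end{proof}

\subparagraph*{Windows.}
Every $x\in X$ defines a \emph{window} $W_x=\{x,\pi(x),\dots,\pi^{k-1}(x)\}$. We regard windows
with different indices as different. By Lemmas~\ref{lem:forest} and~\ref{lem:tour}, all cycles
of $\pi$ have length at least $k$. Hence there are $|X|$ windows, each window has $k$ darts,
and each dart lies in exactly $k$ windows.

\subsection{The Edge Set}

The \emph{descending walk} is the following Markov chain on darts.
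\begin{quote}
At $a$, choose one of the $k$ windows containing $a$ uniformly at random. If $a$ is its
lightest dart, stay at $a$. Otherwise let $b$ be the \emph{predecessor} of $a$ in the window,
that is, its heaviest dart lighter than $a$. Move to $b$ or to $\bar b$, each with probability
$1/2$.
\end{quote}
A walk \emph{visits} the tails of the darts it occupies, including the initial one.

For each edge $e\notin F$, run $r=r(1/2)$ walks of $k$ steps from each of its two darts, with
all $2r$ walks independent. The two groups \emph{meet} if some vertex is visited by both. The
set $E'$ consists of $F$ and all edges whose groups do not meet. We do not require independence
between the walks of different edges.

\subsection{Sparsity}

Let $p_t(a)$ be the distribution of the vertex visited at time $t$ by a walk from $a$. An edge
with darts $a,\bar a$ is \emph{bad} if $\ov(p_t(a),p_t(\bar a))<1/2$ for all $0\le t<k$. The
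set $B$ of bad edges does not depend on the seed.

\begin{lem}\label{lem:entropy}
$|B|\le\eps n$.
\end{lem}
\begin{proof}
Let $\Phi_t=\sum_{a\in X}H(p_t(a))$ and $m_t(b)=(p_t(b)+p_t(\bar b))/2$. Conditioning on the
first step writes $p_{t+1}(a)$ as an average of $k$ distributions, one for each window
containing $a$. If $a$ has a predecessor $b$ in the window, that distribution is $m_t(b)$.
Otherwise we use only that its entropy is nonnegative.

Within one window, every dart except the heaviest is the predecessor of exactly one dart. So
concavity of $H$, summed over all $a$, gives
\[
\Phi_{t+1}\;\ge\;\frac1k\sum_{x\in X}\Bigl(\sum_{b\in W_x}H(m_t(b))-\ln n\Bigr)
\;=\;\sum_{b\in X}H(m_t(b))-\frac{|X|\ln n}{k},
\]
where the term $\ln n$ accounts for the heaviest dart of $W_x$.

An edge with darts $b,\bar b$ contributes $2H(m_t(b))$ to the last sum. By~\eqref{eq:gain},
this is at least its contribution to $\Phi_t$, and exceeds it by at least $1/4$ if the edge is
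bad and $t<k$. Thus
\[
\Phi_{t+1}-\Phi_t\ge\frac{|B|}4-\frac{|X|\ln n}{k}\qquad(0\le t<k).
\]
Sum over $t$ and use $\Phi_k-\Phi_0\le|X|\ln n$. This yields $|B|\le 8|X|\ln n/k\le\eps n$.
\end{proof}

\begin{lem}\label{lem:sparse}
W.h.p., $|E'|\le(1+\eps)n$.
\end{lem}
\begin{proof}
If $e\notin F\cup B$, the distributions from its two darts have overlap at least $1/2$ at some
time $t<k$. By Lemma~\ref{lem:birthday}, its groups meet except with probability at most
$n^{-c-2}$. A union bound over the edges shows that w.h.p.\ $E'\subseteq F\cup B$.
\end{proof}

\subsection{Connectivity}

\begin{lem}\label{lem:connected}
$(V,E')$ is connected for every outcome of the walks.
\end{lem}
\begin{proof}
We claim that a walk from a dart of $e$ visits only one component of $(V,F\cup E_{<e})$. The
edge of the current dart never becomes heavier. Consider a move from $a$ to $b$ or $\bar b$,
where $b$ is the predecessor of $a$ in some window. The tails of $a$ and $b$ are connected in
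$F$ by Lemma~\ref{lem:tour}. If the edge of $b$ is in $E_{<e}$, it joins the tails of $b$ and
$\bar b$. If not, then $a$ and $b$ are the two darts of $e$, so $\bar b=a$. This proves the
claim.

Consequently the ends of a deleted edge $e$ are connected in $F\cup E_{<e}$. Since
$F\subseteq E'$, induction from lighter to heavier edges shows that the ends of every edge of
$G$ are connected in $E'$.
\end{proof}

\section{The Local Algorithm}\label{sec:local}

\begin{algorithm}[ht]
\caption{LSSG by descending walks}\label{alg:main}
\textbf{Seed:} $2r$ strings of $k(1+\log_2k)$ random bits, shared by all calls.\\
\textbf{Input:} an edge $\{u,v\}$ with $u<v$.
\begin{enumerate}
\item If $\{u,v\}\in F$, return \textbf{true}.
\item Run $r$ descending walks of $k$ steps from $(u,v)$ using the first $r$ strings, and $r$
such walks from $(v,u)$ using the other $r$ strings.
\item Return \textbf{false} if the two groups meet, and \textbf{true} otherwise.
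\end{enumerate}
\end{algorithm}

\begin{thm}\label{thm:main}
There is an LSSG algorithm whose query complexity, seed length and running time are
$\tO(\sqrt n)\cdot\poly(\Delta/\eps)$ in the worst case. It makes
$O(\sqrt n\,\Delta^4\eps^{-3}\log^4n)$ queries per call.
\end{thm}
\begin{proof}
A step of a walk needs $\log_2k$ bits to choose a window and one bit to choose a direction.
Algorithm~\ref{alg:main} therefore decides membership in the set $E'$ of
Section~\ref{sec:walks}, and it is an LSSG algorithm by Lemmas~\ref{lem:sparse}
and~\ref{lem:connected}. Its seed has $O(rk\log k)$ bits.

A call simulates at most $2rk$ steps. Each step lists one window using $O(k)$ evaluations of
$\pi$ or $\pi^{-1}$. Each evaluation reads an incidence list and tests one edge for membership
in $F$, which takes $O(k\Delta)$ queries by Lemma~\ref{lem:forest}. The total is
$O(rk^3\Delta)$ queries, where $r=O(\sqrt n\log n)$ and $k=O(\Delta\log n/\eps)$. If sets of
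vertices are kept in balanced search trees, the running time is larger by only a
polylogarithmic factor.
\end{proof}

\section{Stretch Factor}\label{sec:stretch}

This section is not needed for Theorem~\ref{thm:main}. The detours found above can be long,
because the trees may be deep and the walks may cross edges that are themselves deleted. We now
use shallow trees, and walks of constant length that cross only edges of a retained sample.

We may assume $\Delta/\eps\le n$, since otherwise we can afford to read $G$ and output a
spanning tree, whose stretch is below $\Delta/\eps$. Fix a constant integer $h\ge1$. Let $\beta$
be the largest power of two with $\beta\le\eps/(2\Delta)$, and let $g$ be the smallest power of
two with $g^h>\Delta n$. In this section $k=g/\beta^2$, and $F$ and $E'$ are defined anew. We
generate $j$-wise independent values in the usual way, by random polynomials of degree less
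than $j$ over a field of characteristic two. Each output bit then costs $\tO(j)$ seed bits and
evaluation time.

\subsection{A Shallow Forest}

We use the random shifts of Miller, Peng and Xu~\cite{MPX13}, which also underlie~\cite{EN17},
with the capped geometric distribution of Forster, Gr\"osbacher and de Vos~\cite{FGV21}.

Let $\ell=O(\Delta\log n/\eps)$ be the least integer with $(1-\beta)^\ell\le1/k$. Every vertex
$u$ draws a \emph{shift} $s_u\in\{0,\dots,\ell\}$ with $\Pr[s_u\ge j]=(1-\beta)^j$ for
$0\le j\le\ell$. It is a \emph{center} if $s_u=\ell$, which has probability between $1/(2k)$
and $1/k$. The \emph{root} $\sigma(v)$ of $v$ is the vertex $u$ with the largest \emph{score}
$s_u-d(u,v)$, where $d$ is distance in $G$ and ties go to the smallest $u$. If
$\sigma(v)\neq v$, the \emph{parent} of $v$ is its smallest neighbor closer to $\sigma(v)$.

Passing from $v$ to its parent raises the score of $\sigma(v)$ by one and every other score by
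at most one, so both vertices have the same root. The parent edges thus form a forest $F$ with
one tree for each root. Its depth is at most $\ell$, since the winning score at $v$ is at least
$s_v\ge0$. Define $\pi$ from this forest as before.

Let $N_v$ be the smallest ball around $v$ with at least $\min\{n,Ck\ln n\}$ vertices, for a
large constant $C$. Then $|N_v|\le\kappa=\lceil(\Delta+1)Ck\ln n\rceil$. We take the shifts to
be $2\kappa$-wise independent. Except with probability at most $n^{-C/2}$, the ball $N_v$ equals
$V$ or contains a center. In that case $\sigma(v)\in N_v$, and the root and parent of $v$ are
found by exploring $N_v$ and evaluating its shifts. (Otherwise we explore all of $G$.)

Call a tree \emph{central} if its root is a center. Among the edges between different trees,
let $E_1$ contain those joining two central trees, and let $E_0$ contain the rest.

\begin{lem}\label{lem:cut}
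$\Exp|E_0|\le\eps n+1$.
\end{lem}
\begin{proof}
Except with probability at most $2n^{-C/2}$, the shifts on $N_v\cup N_w$ decide whether
$\{v,w\}\in E_0$. At an additive cost of $1$ in the expectation, we may therefore treat all
shifts as independent.

Fix a dart $(v,w)$ and a vertex $u$, and condition on all shifts but $s_u$. Suppose that
$\sigma(v)=u$ is possible. Then it holds exactly when $s_u\ge j$, for some $0\le j\le\ell$.
Scores at $v$ and $w$ differ by at most one, so $s_u\ge j+2$ implies $\sigma(w)=u$. Hence
\[
\Pr[\sigma(v)=u\ne\sigma(w),\ s_u<\ell]\le\Pr[s_u\in\{j,j+1\},\ s_u<\ell]
\le2\beta(1-\beta)^j=2\beta\Pr[\sigma(v)=u].
\]
Removing the conditioning and summing over $u$ and all darts gives the bound
$2\beta|X|\le\eps n$.
\end{proof}

\subsection{The Edges between Central Trees}

Let $S=S_1\cup\dots\cup S_{\beta k}$, where each $S_i$ contains every edge with probability
$1/k$, pairwise independently. The sets $S_i$ are independent of each other and of the shifts.
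Note that $\Exp|S|\le\beta|E|\le\eps n$.

A step of the new walk goes from $a$ to $\pi^j(a)$, with $j$ uniform in $\{-k+1,\dots,k\}$. If
the edge of that dart is in $S$, the step then reverses the dart with probability $1/2$. Put
$\gamma=(\beta^2/4)^h/(32k^2)$. For $e\in E_1\setminus S$, run $r(\gamma)$ walks of $h+1$ steps
from each dart of $e$, with shared random strings as in Algorithm~\ref{alg:main}. The set $E'$
consists of $F\cup E_0\cup S$ and the edges of $E_1\setminus S$ whose two groups do not meet.

The next proof combines sampling in the spirit of~\cite{KKT95} with a ball-growing count of the
kind used for greedy spanners (cf.~\cite{PT26}).

\begin{lem}\label{lem:balls}
In expectation, at most $4h\eps n+1$ edges of $E_1\setminus S$ belong to $E'$.
\end{lem}
\begin{proof}
Cut the cycles of $\pi$ that belong to central trees into as few \emph{arcs} of at most $k$
consecutive darts as possible. The number $M$ of arcs is at most $|X|/k$ plus the number of
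centers, so $\Exp M\le2\Delta n/k$. Also $M\le|X|<g^h$.

Fix the shifts and reveal $S_1,S_2,\dots$ in rounds. Each edge of $E_1$ sampled so far links the
arcs of its two darts. Let $\Gamma_t(A)$ be the set of arcs within $t$ links of the arc $A$. An
edge of $E_1$ is \emph{close} if its arcs can be named $A,A'$ so that
\begin{equation}\label{eq:close}
|\Gamma_{t+1}(A)\cap\Gamma_t(A')|\ge g^t/2\qquad\text{for some }0\le t<h.
\end{equation}
Otherwise it is \emph{far}. Close edges stay close in later rounds.

\emph{Few edges remain far.} The \emph{level} of $A$ is the least $t\ge0$ with
$|\Gamma_{t+1}(A)|<g^{t+1}$. Levels are less than $h$ and never decrease. Before each round,
assign every far edge to the arc of lower level among its two arcs, breaking ties arbitrarily.
Call this arc $A$, its level $t$, and the other arc $A'$. Then $|\Gamma_t(A')|\ge g^t$, so
sampling the edge adds more than $g^t/2$ arcs to $\Gamma_{t+1}(A)$.

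Say that an arc \emph{advances} in a round if an edge assigned to it is sampled. An arc advances
at most $2g$ times on each level, so there are at most $2ghM$ advances in total. An arc with
$j\le k$ assigned edges advances with probability at least $j/k-\binom j2/k^2\ge j/(2k)$. Let
$Z$ count the edges that are far at the end. They were far before each of the $\beta k$ rounds,
so $\beta k\cdot\Exp Z/(2k)\le2ghM$. Averaging over the shifts gives
\[
\Exp Z\le\frac{8gh\Delta n}{\beta k}=8h\beta\Delta n\le4h\eps n .
\]

\emph{Close edges outside $S$ are deleted.} Fix $S$ as well. From any dart of an arc, one step
reaches any prescribed dart $b$ of that arc with probability at least $1/(4k)$. The same holds
for $\bar b$ if the edge of $b$ is in $S$. Suppose an edge satisfies~\eqref{eq:close}, and take
the first dart of any arc in the intersection. A walk from either dart of the edge is there at
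time $t+2\le h+1$ with probability at least $(4k)^{-t-2}$. The two distributions on darts at
that time thus have overlap at least
\[
\tfrac12g^t(4k)^{-t-2}=(\beta^2/4)^t/(32k^2)\ge\gamma,
\]
and passing to tails cannot decrease the overlap. By Lemma~\ref{lem:birthday}, the expected
number of close edges whose groups fail to meet is at most $1$.
\end{proof}

\begin{thm}\label{thm:stretch}
For every constant $\delta>0$ there is an LSSG algorithm whose output always has stretch
$O(\Delta\log n/\eps)$. Its seed length is $\tO(n^{1/2+\delta})\cdot\poly(\Delta/\eps)$, and
w.h.p.\ the same bound holds for the query complexity and running time of all calls. The hidden
constants and the degree of the polynomial depend on $\delta$.
\end{thm}
\begin{proof}
The ends of a deleted edge lie in one tree, or else are joined by two walks that meet. In both
cases they are connected by at most $2h+2$ edges of $S$ and at most $2h+3$ tree paths of length
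at most $2\ell$. So $(V,E')$ is connected and has stretch $O(h\ell)$.

In counting resources we suppress factors $\poly(\Delta/\eps)$. A call simulates
$\tO(k^2\sqrt n)$ steps. Each step makes one test for membership in $S$, in time $\tO(k)$, and
at most $k$ evaluations of $\pi$ or $\pi^{-1}$. W.h.p., every test for membership in $F$, $E_0$
or $E_1$ inspects $\tO(k)$ vertices and computes their shifts in time $\tO(k)$ each. The total
is $\tO(k^5\sqrt n)=\tO(n^{1/2+5/h})$, which also bounds the seed length. We choose
$h\ge5/\delta$.

The surplus $|E'|-(n-1)$ is nonnegative, and by Lemmas~\ref{lem:cut} and~\ref{lem:balls} its
expectation is $O(h\eps n)$. Running the construction with $\eps$ reduced by a constant factor
makes the expectation at most $\eps n/4$. By Markov's inequality, the surplus is then at most
$\eps n/2$ with probability at least $1/2$.

As in~\cite{LL18}, we finish by trying $O(\log n)$ independent seeds; w.h.p.\ one of them has
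such a surplus. For each seed, estimate $|E'|$ by running the algorithm on
$O((\Delta/\eps)^2\log n)$ random pairs of a vertex and a list index. By Hoeffding's
inequality, w.h.p.\ all estimates are accurate to within $\eps n/4$. The seed with the smallest
estimate then has surplus at most $\eps n$, and we answer according to it. The sampled pairs are
part of the shared randomness, so every call selects the same seed.
\end{proof}

Taking $\delta=1/6$ recovers the complexity bound and the stretch bound of~\cite{LL18} with a
single algorithm.

\end{document}
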